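\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{propone}{Proposition 1}
\newtheorem*{rado}{Rado's Theorem}
\newtheorem*{axs}{Ax--Schanuel Theorem}
\newtheorem*{ratner}{Ratner's Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{exone}{Example 1}
\newtheorem*{conv}{Conventions}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\into}{\longrightarrow}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
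\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\title{Existential closedness for the modular $j$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F03, 11U09; Secondary 03C60, 37A17}
\keywords{Modular function, existential closedness, limits of leaves,
  horocycle flow}

\begin{document}

\begin{abstract}
  Let $j$ be the modular function, extended to $\CC \setminus \RR$ by
  Schwarz reflection.  We prove that every broad and free irreducible
  subvariety of $\CC^{2n}$ contains a Zariski dense set of points of
  the form $(z_1, \dots, z_n, j(z_1), \dots, j(z_n))$.  This is the
  Existential Closedness Conjecture for $j$.  If all $z_k$ are
  required to lie in the upper half-plane, the statement is false in
  general, and we prove it under an additional hypothesis.
\end{abstract}

\maketitle

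\section*{Introduction}

This paper is about systems of polynomial equations in complex
unknowns $z_1, \dots, z_n$ and their values $j(z_1), \dots, j(z_n)$
under the modular function.  The question of when such a system is
solvable goes back to Zilber's work \cite{zil} on complex
exponentiation.  He conjectured, roughly, that a system of exponential
polynomial equations has a solution unless some part of it is
overdetermined or clashes with the functional equation of $\exp$.  The
analogous statement for $j$ is known as the \textit{Existential
  Closedness Conjecture}; see Aslanyan and Kirby \cite{asl-kir},
Eterovi\'c \cite{ete} and the survey \cite{asl}.  It is the
counterpart, for intersections that are expected to exist, of the
modular Schanuel and Zilber--Pink conjectures.

Aslanyan, Eterovi\'c and Kirby \cite{aek} proved a version of the
conjecture for differential fields, and Aslanyan and Kirby
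\cite{asl-kir} proved a ``blurred'' version, in which the graph of $j$
is replaced by a dense union of its translates.  For $j$ itself,
Eterovi\'c and Herrero \cite{ete-her} treated the systems that impose
no algebraic relation on $z_1, \dots, z_n$.  Gallinaro \cite{gal}
treated those consisting of real M\"obius relations among the $z_k$
and separate algebraic relations among the $j(z_k)$.  Eterovi\'c and
Zhao \cite{ete-zha} obtained results of these two kinds for Shimura
varieties.  To our knowledge, the general case has remained open.  We
prove it here; some terminology is needed for the statement.

Let $\HH$ be the upper half-plane.  We extend $j$ from $\HH$ to $\CC
\setminus \RR$ by Schwarz reflection, which amounts to putting $j(-z)
= j(z)$.  Two elements $f,g$ of a field containing $\CC$ are
\textbf{equivalent} if $g(cf+d) = af+b$ for some
$\left(\begin{smallmatrix} a&b\\ c&d \end{smallmatrix}\right) \in
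\GL_2(\QQ)$.  We write $\td$ for transcendence degree over $\CC$.

Let $V \subseteq \CC^{2n}$ be an irreducible algebraic variety, and
regard the coordinates $x_1, \dots, x_n, y_1, \dots, y_n$ as functions
on $V$.  We call $V$ \textbf{broad} if
\begin{equation*}
  \td \CC(x_k,y_k:\ k \in I) \ge |I| \quad\text{for every } I
  \subseteq \{1, \dots, n\}.
\end{equation*}
We call $V$ \textbf{weakly free} if $x_1, \dots, x_n$ are nonconstant
and pairwise inequivalent.  It is \textbf{free} if, in addition, $y_1,
\dots, y_n$ are nonconstant and no two of them satisfy a modular
equation.  A \textbf{solution} in $V$ is a point $p \in V$ such that
$x_k(p) \notin \RR$ and $y_k(p) = j(x_k(p))$ for every $k$.  The
conjecture asserts that if $V$ is broad and free, then the solutions
are Zariski dense in $V$.

\begin{mainthm}
  Let $V \subseteq \CC^{2n}$ be irreducible, broad and weakly free.
  Then the solutions in $V$ are Zariski dense in $V$.  In particular,
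  the Existential Closedness Conjecture for $j$ holds.
\end{mainthm}

Eterovi\'c \cite{ete} reduced the existence of \textit{generic}
solutions to this density statement, assuming modular versions of the
conjectures of Schanuel and Zilber--Pink.  Here are two more concrete
consequences.

\begin{corone}
  \begin{enumerate}
  \item Let $g_1, \dots, g_n \in \CC(z)$ be nonconstant and pairwise
    inequivalent, and let $F \in \CC[z,y_1, \dots, y_n] \setminus
    \CC[z]$.  Then the equation $F\big(z, j(g_1(z)), \dots,
    j(g_n(z))\big) = 0$ has infinitely many solutions.
  \item Let $X,W \subseteq \CC^n$ be irreducible varieties such that
    the coordinates on $X$ are nonconstant and pairwise inequivalent.
    Assume that $\dim \Pi_I(X) + \dim \Pi_I(W) \ge |I|$ for every
    coordinate projection $\Pi_I:\CC^n \into \CC^I$.  Then $W \cap
    j\big(X \cap (\CC \setminus \RR)^n\big)$ is Zariski dense in $W$.
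  \end{enumerate}
\end{corone}

The conjecture is sometimes stated with $\HH$ in place of $\CC
\setminus \RR$, for varieties that meet $\HH^n \times \CC^n$.  In that
form it fails for an elementary reason.

\begin{exone}
  The map $z \mapsto 3i + (z-i)/(z+i)$ sends $\HH$ onto the disc $D$
  with center $3i$ and radius $1$.  Choose $c > \sup_{z \in D}
  |j(z)-z|$, and let $V \subseteq \CC^4$ be the surface
  \begin{equation*}
    (x_2-3i)(x_1+i) = x_1-i, \qquad y_2 = x_2+c.
  \end{equation*}
  Then $V$ is irreducible, broad and free, and it meets $\HH^2 \times
  \CC^2$.  But no solution in $V$ has $x_1 \in \HH$.
\end{exone}

Our method does give solutions in the upper half-plane when $V$ is
suitably placed with respect to $\RR^n$.

\begin{thmone}
  Let $V \subseteq \CC^{2n}$ be irreducible and free, and let $X$ be
  the Zariski closure of its image under $x = (x_1, \dots, x_n)$.
  Assume that
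  \begin{enumerate}
  \item[(i)] $X$ is defined over $\RR$ and has a smooth real point at
    which some tangent vector has all its coordinates positive;
  \item[(ii)] for every $I \subseteq \{1, \dots, n\}$,
    \begin{equation*}
      \td \CC(x_k:\ k \in I) + \td \CC(x,\, y_k:\ k \in I) - \td
      \CC(x) \ge |I|.
    \end{equation*}
  \end{enumerate}
  Then the solutions with $x \in \H^n$ are Zariski dense in $V$,
  where $\H^n$ stands for the product $\HH \times \cdots \times \HH$.
\end{thmone}

Both conditions hold if $X = \CC^n$, and for $V = X \times W$
condition (ii) is broadness.  So for free varieties, Theorem 1
contains the results of \cite{ete-her} and \cite{gal} described above.

Our use of limits has a precedent in Lion and Speissegger's theorem of the
complement for nested subpfaffian sets \cite{lio-spe}.  They regard
the frontier of a leaf as a Hausdorff limit of integral manifolds.
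After lifting these manifolds by their tangent spaces, they recognize
the limit as being made of leaves of a new distribution, and they
treat a system of equations by induction along a nested sequence of
leaves.  Their theorems do not apply here, because the graph of $j$ is
not definable in an o-minimal structure, but we too pass to limits.  In place
of an upper bound for the frontier, this yields a large supply of limit
leaves, and these produce solutions.

More precisely, let $g_1, \dots, g_m$ be nonconstant, pairwise
inequivalent real analytic functions on an interval, and consider the
curve
\begin{equation*}
  z \mapsto \big(j(g_1(z)), \dots, j(g_m(z))\big).
\end{equation*}
We lift it to the $m$th power of the unit tangent bundle of the
modular surface and take limits of smaller and smaller pieces, as $z$
approaches the real axis.  These limits are pieces of the curves $w
\mapsto (j(a_1w), \dots, j(a_mw))$, with $a_k \in \PSL_2(\RR)$, which
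correspond to the leaves of a homogeneous foliation.  By Ratner's
theorem, \textit{every} such curve occurs (Sections \ref{leaves} and
\ref{limits}).  This gives:

\begin{propone}
  Let $\Delta \subseteq \CC$ be a disc with real center, and let $g_1,
  \dots, g_m$ be holomorphic on $\Delta$, real on $\Delta \cap \RR$,
  nonconstant and pairwise inequivalent, with $g_1(z) = z$.  Let $P'
  \subseteq \CC^{m-1}$ be a polydisc and $h:\Delta \times P' \into
  \CC$ be holomorphic.  Then there is a point $(z,t_2, \dots, t_m) \in
  \Delta \times P'$ such that no $g_k(z)$ is real and
  \begin{equation*}
    h(z,t_2, \dots, t_m) = j(z), \qquad t_k = j(g_k(z)) \quad\text{for
    } k = 2, \dots, m.
  \end{equation*}
\end{propone}

Ratner's theorem was brought to this problem in \cite{gal} and
\cite{ete-zha}.  The approximation of expanding curves by unipotent
orbits is familiar from the work of Shah \cite{sha}, and solutions
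near the real axis are obtained from Rouch\'e's theorem in
\cite{ete-her}.

What matters in Proposition 1 is that $h$ is arbitrary and $\Delta
\times P'$ is arbitrarily small.  This allows an induction on $n$,
which we carry out in four steps:
\begin{itemize}
\item[(S1)] we find a variable, say $x_1$, that can be fixed without
  making the equations of index $k>1$ overdetermined (Lemma
  \ref{transversal});
\item[(S2)] we give $x_1$ a \textit{real} value and go through the
  variables $x_k$ that become determined one after the other,
  postponing the equation $y_k = j(x_k)$ if $x_k$ is forced to be real
  and imposing it otherwise (Proposition \ref{nested_prop});
\item[(S3)] we solve the equations not yet considered by the inductive
  hypothesis, and we make the solution depend holomorphically on the
  parameters (Lemma \ref{sections});
\item[(S4)] we solve the first equation and the postponed ones by
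  Proposition 1.
\end{itemize}
In (S2), the Ax--Schanuel theorem of Pila and Tsimerman \cite{pil-tsi}
guarantees that the parameters remain generic enough for (S3).

The natural boundary of $j$ is essential to this argument, which
therefore says nothing about Zilber's conjecture for $\exp$.  Nor do
we treat the version of the conjecture involving $j'$ and $j''$; for
the case of one variable, see Aslanyan, Eterovi\'c and Mantova
\cite{aem}.

\begin{conv}
  Varieties are complex, and discs and polydiscs are open and
  nonempty.  We put $G := \PSL_2(\RR)$ and $\Gamma := \PSL_2(\ZZ)$,
  acting on $\HH$ by M\"obius transformations.  For $s \in \RR$, we
  let $u_s \in G$ be the translation $w \mapsto w+s$, and we put $U :=
  \{u_s:\ s \in \RR\}$.  Recall that $j:\HH \into \CC$ is
  $\Gamma$-invariant and surjective, and that its only critical values
  are $0$ and $1728$.  We apply $j$ to tuples coordinatewise.

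  A polydisc $P \subseteq \CC^d$, with $d \ge 1$, is
  \textbf{centered} if its first factor has real center.  We then
  denote the first coordinate by $z$ and let $P_\RR$ be the set of all
  points of $P$ at which $z$ is real.  The words ``null'' and ``almost
  every'' refer to $(2d-1)$-dimensional Lebesgue measure on $P_\RR$.
  To \textbf{shrink} $P$ is to replace it by a centered polydisc
  contained in $P$, possibly with a different center.  Finally,
  $\M(P)$ is the fraction field of the ring of holomorphic functions
  on $P$.  If $P_1 \subseteq P$ is a polydisc, then restriction embeds
  $\M(P)$ in $\M(P_1)$.
\end{conv}

\section{Preliminaries} \label{prelim}

We collect here three lemmas used in steps (S1)--(S3).  The first
rests on the following classical result \cite{rad}.

\begin{rado}
  Let $A_1, \dots, A_n$ be finite subsets of a vector space such that
  $\bigcup_{k \in I} A_k$ spans a space of dimension at least $|I|$,
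  for every $I \subseteq \{1, \dots, n\}$.  Then there are linearly
  independent $a_1 \in A_1, \dots, a_n \in A_n$.
\end{rado}

\begin{lemma}
  \label{transversal}
  Let $n \ge 1$, and let $x_1, \dots, x_n, y_1, \dots, y_n$ belong to
  a field $K \supseteq \CC$.  Assume that no $x_k$ lies in $\CC$ and
  that $\td \CC(x_k,y_k:\ k \in I) \ge |I|$ for every $I$.  Then there
  are algebraically independent $v_1, \dots, v_n$ such that $v_k \in
  \{x_k,y_k\}$ for every $k$ and $v_k = x_k$ for at least one $k$.
\end{lemma}

\begin{proof}
  Elements of $K$ are algebraically independent over $\CC$ if and only
  if their differentials in $\Omega_{K/\CC}$ are linearly independent
  over $K$.  So Rado's Theorem gives algebraically independent $v_k
  \in \{x_k,y_k\}$, and we may assume that $v_k = y_k$ for all $k$.
  If some $dx_k$ lies outside the span of $dy_1, \dots, dy_n$, we
  replace $y_k$ by $x_k$ and are done.

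  Otherwise, we write $dx_k = \sum_l m_{kl}\, dy_l$ and draw an arrow
  from $k$ to $l$ whenever $m_{kl} \ne 0$, allowing $k=l$.  Since
  $dx_k \ne 0$, an arrow leaves every $k$, so there is a directed
  cycle.  Let $S$ be the vertex set of a shortest one.  The only
  arrows between elements of $S$ are those of the cycle, because any
  other would give a shorter cycle.  Hence $(m_{kl})_{k,l \in S}$ has
  exactly one nonzero entry in each row and each column, and is
  invertible.  We may therefore replace $y_k$ by $x_k$ for all $k \in
  S$ at once.
\end{proof}

Next, we need the theorem of Pila and Tsimerman \cite{pil-tsi}, in its
form without derivatives.

\begin{axs}
  Let $P$ be a polydisc, and let $f_1, \dots, f_r:P \into \HH$ be
  holomorphic, nonconstant and pairwise inequivalent.  Let $\rho$ be
  the generic rank of $f = (f_1, \dots, f_r)$.  Then $\td \CC(f, j
  \circ f) \ge r + \rho$.
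\end{axs}

\begin{lemma}
  \label{ax}
  Let $P \subseteq \CC^d$ be a polydisc with coordinates $t = (t_1,
  \dots, t_d)$, and let $f_1, \dots, f_r:P \into \CC \setminus \RR$ be
  holomorphic, nonconstant and pairwise inequivalent.  Then $\td
  \CC(t, f, j \circ f) \ge d+r$.
\end{lemma}

\begin{proof}
  Replacing some $f_k$ by $-f_k$, we may assume that all $f_k$ take
  values in $\HH$.  The differential of every element of $K := \CC(f,
  j \circ f)$ lies in the $\M(P)$-span of $df_1, \dots, df_r$, whose
  dimension is the generic rank $\rho$ of $f$.  Choose $d-\rho$
  coordinates whose differentials are independent modulo this span.
  They are algebraically independent over $K$, and $\td K \ge r+\rho$.
\end{proof}

\begin{lemma}
  \label{sections}
  Let $P \subseteq \CC^d$ be a centered polydisc.
  \begin{enumerate}
  \item The zero set of a nonzero holomorphic function on $P$ meets
    $P_\RR$ in a null set.
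  \item Let $\iota:K \into \M(P)$ be a field embedding, and let
    $\alpha$ be algebraic over $K$.  After shrinking $P$, the map
    $\iota$ extends to an embedding of $K(\alpha)$ such that
    $\iota(\alpha)$ is holomorphic.
  \item Let $Z$ be an analytic subset of a second countable complex
    manifold, and let $\pi:Z \into P$ be holomorphic.  Assume that
    $\pi(Z)$ contains almost every point of $P_\RR$.  After shrinking
    $P$, the map $\pi$ has a holomorphic section over $P$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) By the identity theorem in the variable $z$, the function does
  not vanish identically on $P_\RR$.  It is real analytic on this
  connected manifold, so its zero set there is null.

  (2) Let $Q$ be the image under $\iota$ of the minimal polynomial of
  $\alpha$.  Its discriminant is nonzero.  By (1), there is a point of
  $P_\RR$ near which the coefficients of $Q$ are holomorphic and the
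  discriminant does not vanish.  The implicit function theorem gives a
  holomorphic root of $Q$ near this point, and we send $\alpha$ to
  this root.

  (3) The set $Z$ is a countable union of connected complex
  submanifolds on each of which $\pi$ has constant rank.  This follows
  by induction on $\dim Z$: we remove the singular locus of $Z$ and,
  from each component of the regular part, the locus where the rank is
  not maximal.  If the rank on one of these submanifolds is less than
  $d$, its image is a countable union of manifolds of real dimension
  at most $2d-2$ and so meets $P_\RR$ in a null set.  Hence one of the
  submanifolds of rank $d$ contains a point lying over $P_\RR$.  There
  is a local holomorphic section through this point.
\end{proof}

\section{M\"obius leaves} \label{leaves}

We fix $m \ge 1$.  The space $\Gamma \backslash G$ is the unit tangent
bundle of the orbifold $\Gamma \backslash \HH$.  For $a \in G$, the
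function $j \circ a$ depends only on $\Gamma a$, and it does so
continuously with respect to locally uniform convergence on $\HH$.

\begin{df}
  A \textbf{M\"obius leaf} is an orbit of the diagonal right action of
  $G$ on $(\Gamma \backslash G)^m$.
\end{df}

The map $(\Gamma a_k)_k \mapsto (j(a_k(i)))_k$ sends the M\"obius leaf
through $(\Gamma a_k)_k$ onto the curve $w \mapsto (j(a_1w), \dots,
j(a_mw))$.  In this section, we show that a single horocycle in
general position approaches every point of every M\"obius leaf.  We
use Theorems A and B of \cite{rat}:

\begin{ratner}
  Let $\Lambda$ be a lattice in a connected Lie group $G'$, let
  $(v_s)_{s \in \RR}$ be an $\operatorname{Ad}$-unipotent
  one-parameter subgroup of $G'$, and let $\xi \in \Lambda \backslash
  G'$.  Then there is a closed connected subgroup $H$ containing
  $(v_s)$ such that $\xi H$ is closed and carries an $H$-invariant
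  probability measure $\mu$, and such that $\frac1T \int_0^T
  \varphi(\xi v_s)\, ds \to \int \varphi\, d\mu$ as $T \to \infty$,
  for every bounded continuous function $\varphi$.
\end{ratner}

The following consequence is the topological counterpart of Ratner's
classification of joinings of horocycle flows \cite{rat83}.  We
include the standard argument.

\begin{lemma}
  \label{dense}
  Let $b_1, \dots, b_m \in G$ be such that $b_1(\infty), \dots,
  b_m(\infty)$ are irrational real numbers and pairwise inequivalent.
  Then for all $a_1, \dots, a_m \in G$, there is a sequence $s_\nu \to
  +\infty$ such that $\Gamma b_k u_{s_\nu} \to \Gamma a_k$ for every
  $k$.
\end{lemma}

\begin{proof}
  We apply Ratner's Theorem to $G^m$, $\Gamma^m$, $v_s = (u_s, \dots,
  u_s)$ and $\xi = (\Gamma b_k)_k$.  It suffices to show that $H =
  G^m$, for then $\mu$ has full support.

  For $I \subseteq \{1, \dots, m\}$, let $H_I$ be the projection of
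  $H$ to $G^I$, a connected Lie subgroup with Lie algebra $\hh_I$.
  The group $\Lambda_I := H_I \cap \prod_{k \in I} b_k^{-1} \Gamma
  b_k$ is discrete, and $\mu$ pushes forward to an invariant
  probability measure on $\Lambda_I \backslash H_I$.  So $\Lambda_I$
  is a lattice in $H_I$.

  Let $I = \{k\}$.  The connected Lie subgroups of $G$ containing $U$
  are $U$, the stabilizer of $\infty$, and $G$.  The second is not
  unimodular and hence has no lattice.  If $H_I = U$, then $\Gamma$
  contains a parabolic element fixing $b_k(\infty)$, which is
  impossible because $b_k(\infty)$ is irrational.  Thus $H_I = G$.

  Next, let $I = \{k,l\}$ with $k \ne l$, and suppose that $H_I \ne
  G^2$.  Since $\mathfrak{sl}_2(\RR)$ is simple and $\hh_I$ projects
  onto both factors, $\hh_I$ is the graph of an automorphism of
  $\mathfrak{sl}_2(\RR)$, that is, of conjugation by some $c \in
  \PGL_2(\RR)$.  Hence $H_I = \{(h, chc^{-1}):\ h \in G\}$.  As
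  $(u_s,u_s) \in H_I$, the element $c$ commutes with $U$, so $c \in
  U$.  Put $\gamma := b_l c b_k^{-1}$.  Since $\Lambda_I$ is a lattice
  in $H_I$, the group $\Gamma \cap \gamma^{-1} \Gamma \gamma$ is a
  lattice in $G$, and therefore has finite index in both $\Gamma$ and
  $\gamma^{-1}\Gamma\gamma$.  It follows that $\gamma$ preserves the
  set $\QQ \cup \{\infty\}$ of cusps of $\Gamma$, so $\gamma$ is given
  by a rational matrix.  But $\gamma(b_k(\infty)) = b_l(\infty)$,
  contrary to the hypothesis.

  Thus the Lie algebra $\hh$ of $H$ projects onto every pair of
  factors.  We may assume that $m \ge 2$, and we fix $k$.  For $l \ne
  k$, the ideal $\mathfrak{n}_l$ of all elements of $\hh$ with zero
  $l$th component projects onto the $k$th factor.  The iterated
  bracket of the $\mathfrak{n}_l$, with $l \ne k$, is contained in the
  $k$th factor, and it projects onto this factor because
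  $\mathfrak{sl}_2(\RR)$ is perfect.  So $\hh$ contains every factor.
\end{proof}

\section{Limits at the real axis} \label{limits}

The aim of this section is Proposition 1.  With a view to Theorem 1,
we allow $e \ge 0$ additional variables $v$.  Let $g_1, \dots, g_m$ be
holomorphic functions of $(z,v)$ near $0 \in \CC \times \CC^e$ such
that
\begin{enumerate}
\item[(i)] $g_k(z,0)$ is real for real $z$, and $c_k := \partial_z
  g_k(0) > 0$, for every $k$;
\item[(ii)] the numbers $g_1(0), \dots, g_m(0)$ are irrational and
  pairwise inequivalent.
\end{enumerate}
We define linear forms $\ell_k(\omega) := c_k^{-1}\, \partial_v
g_k(0)\, \omega$ on $\CC^e$, and we put
\begin{equation*}
  \Omega := \big\{(w,\omega) \in \CC \times \CC^e:\ w + \ell_k(\omega)
  \in \HH \text{ for all } k\big\}.
\end{equation*}
The small pieces whose limits we take are parametrized by the maps
\begin{equation*}
  \phi_s(w,\omega) := \left(-\frac1{w+s},\ \frac{\omega}{s^2}\right),
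\end{equation*}
which tend to $0$ locally uniformly as $s \to +\infty$.

\begin{prop}
  \label{limit_prop}
  For all $a_1, \dots, a_m \in G$, there is a sequence $s_\nu \to
  +\infty$ with the following property.  On each compact subset of
  $\,\Omega$ and for every $k$, the function $g_k \circ \phi_{s_\nu}$
  takes values in $\HH$ for all large $\nu$, and
  \begin{equation*}
    j\big(g_k(\phi_{s_\nu}(w,\omega))\big) \longrightarrow
    j\big(a_k(w + \ell_k(\omega))\big) \quad\text{uniformly.}
  \end{equation*}
\end{prop}

\begin{proof}
  Put $\kappa_k := \partial_z^2 g_k(0)/(2c_k) \in \RR$, and define
  \begin{equation*}
    b_k(w) := g_k(0) - \frac{c_k}{w + \kappa_k}.
  \end{equation*}
  Then $b_k \in G$ by (i), and $b_k(\infty) = g_k(0)$.  By Taylor's
  formula, uniformly for bounded $(w,\omega)$,
  \begin{align*}
    g_k(\phi_s(w,\omega)) - g_k(0) &= -\frac{c_k}{w+s} +
    \frac{c_k(\kappa_k + \ell_k(\omega))}{s^2} + O(s^{-3}) \\
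    &= -\frac{c_k}{s} \left(1 - \frac{w + \kappa_k +
        \ell_k(\omega)}{s} + O(s^{-2})\right).
  \end{align*}
  Since $b_k^{-1}(\zeta) = -c_k/(\zeta - g_k(0)) - \kappa_k$, it
  follows that
  \begin{equation}
    \label{osculate}
    g_k(\phi_s(w,\omega)) = b_k u_s\big(w + \ell_k(\omega) +
    O(s^{-1})\big).
  \end{equation}
  By (ii) and Lemma \ref{dense}, there is a sequence $s_\nu \to
  +\infty$ such that $\Gamma b_k u_{s_\nu} \to \Gamma a_k$ for all
  $k$.  Then $j \circ b_k u_{s_\nu} \to j \circ a_k$ locally uniformly
  on $\HH$, and the proposition follows from \eqref{osculate}.
\end{proof}

\begin{proof}[Proof of Proposition 1]
  Choose $\tau \in \Delta \cap \RR$ such that all $g_k'(\tau)$ are
  nonzero and the numbers $g_k(\tau)$ are irrational and pairwise
  inequivalent.  This excludes only the zeros of countably many
  nonzero holomorphic functions on $\Delta$.  Since $j$ is even, we
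  may replace $g_k$ by $-g_k$ where necessary and assume that
  $g_k'(\tau) > 0$ for all $k$.  Then Proposition \ref{limit_prop}
  applies, with $e=0$, to the functions $g_k(\tau + z)$.

  Fix $\eta = (\eta_2, \dots, \eta_m) \in P'$, and choose $a_1, \dots,
  a_m \in G$ such that $j(a_1(i)) = h(\tau,\eta)$ and $j(a_k(i)) =
  \eta_k$ for $k \ge 2$.  Let $D$ be a disc centered at $i$ whose
  closure lies in $\HH$ and is mapped into $P'$ by $(j \circ a_2,
  \dots, j \circ a_m)$.  The function
  \begin{equation*}
    F(w) := j(a_1w) - h\big(\tau, j(a_2w), \dots, j(a_mw)\big)
  \end{equation*}
  is holomorphic on $D$ and vanishes at $i$.  We may assume that $F$
  is not identically zero.  Indeed, $j \circ a_1$ is not constant on
  any circle, so there is a $\rho \in G$ fixing $i$ such that $j \circ
  a_1\rho \ne j \circ a_1$; if $F = 0$, we replace $a_1$ by $a_1\rho$.

  Let $(s_\nu)$ be given by Proposition \ref{limit_prop}, and put
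  $z_\nu(w) := \tau - 1/(w+s_\nu)$.  For large $\nu$, the function
  \begin{equation*}
    F_\nu := j \circ z_\nu - h\big(z_\nu,\ j \circ g_2 \circ z_\nu,
    \dots, j \circ g_m \circ z_\nu\big)
  \end{equation*}
  is defined and holomorphic on $D$, and $F_\nu \to F$ uniformly.  By
  Hurwitz's theorem, some $F_\nu$ has a zero $w \in D$.  We take $z :=
  z_\nu(w)$ and $t_k := j(g_k(z))$.
\end{proof}

\section{Nested equations} \label{nested}

We now carry out step (S2).  Let $r \ge 1$, and let
\begin{equation*}
  L = \CC(x_1, \dots, x_r, y_2, \dots, y_r)
\end{equation*}
be a field extension of $\CC$; note that $y_1$ does not appear.

\begin{df}
  The given generators of $L$ are \textbf{nested} if
  \begin{enumerate}
  \item[(i)] $x_1, y_2, \dots, y_r$ are algebraically independent over
    $\CC$;
  \item[(ii)] $x_l$ is algebraic over $\CC(x_1, y_2, \dots, y_{l-1})$,
    for $l = 2, \dots, r$;
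  \item[(iii)] $x_1, \dots, x_r$ lie outside $\CC$ and are pairwise
    inequivalent.
  \end{enumerate}
\end{df}

\begin{prop}
  \label{nested_prop}
  Assume that the generators of $L$ are nested.  Then there are a set
  $S \subseteq \{2, \dots, r\}$, a centered polydisc $P$ with
  coordinates $z$ and $(t_k)_{k \in S}$, and an embedding $\iota:L
  \into \M(P)$ over $\CC$ that sends the generators to holomorphic
  functions, such that
  \begin{enumerate}
  \item $\iota(x_1) = z$;
  \item for $k \in S$, the function $\iota(x_k)$ depends only on $z$
    and is real for real $z$, and $\iota(y_k) = t_k$;
  \item for $k \in \{2, \dots, r\} \setminus S$, the function
    $\iota(x_k)$ takes no real value, and $\iota(y_k) = j \circ
    \iota(x_k)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  We use induction on $r$.  For $r=1$, any disc with real center will
  do.  Let $r>1$, and let $S$, $P$ and $\iota$ be given for the field
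  $L'$ generated by $x_1, \dots, x_{r-1}, y_2, \dots, y_{r-1}$.
  Properties (1)--(3) are preserved when $P$ is shrunk.  So by Lemma
  \ref{sections}(2), we may assume that $\iota$ is defined on $K :=
  L'(x_r)$ and that $f := \iota(x_r)$ is holomorphic.  We have $\td K
  = r-1$, and $y_r$ is transcendental over $K$.  We may therefore
  extend $\iota$ by sending $y_r$ to any function transcendental over
  $\iota(K)$. \medskip

  \noindent\textbf{Case 1: $f$ is real on $P_\RR$.}  For each real
  $z$, the holomorphic function $f(z,\cdot)$ is real-valued, hence
  constant.  So the derivatives $\partial f/\partial t_k$ vanish on
  $P_\RR$, and hence on $P$.  Thus $f$ depends only on $z$.  We
  multiply $P$ by a disc with a new coordinate $t_r$, add $r$ to $S$
  and put $\iota(y_r) := t_r$. \medskip

  \noindent\textbf{Case 2: $f$ is not real at some point of $P_\RR$.}
  Shrinking $P$ around this point, we may assume that $f$ takes no
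  real value.  We keep $S$ and wish to put $\iota(y_r) := j \circ f$.
  Let $N := \{2, \dots, r\} \setminus S$, so that $\dim P + |N| = r$.
  Since $\iota$ is an embedding, the functions $\iota(x_k)$, with $k
  \in N$, are nonconstant and pairwise inequivalent.  The field
  $\iota(K)(j \circ f)$ contains these functions, their compositions
  with $j$, and the coordinates of $P$.  By Lemma \ref{ax}, its
  transcendence degree is at least $r$.  Hence $j \circ f$ is
  transcendental over $\iota(K)$, as required.
\end{proof}

\begin{rmk}
  The functions in (2) need not be algebraic: for instance, $j(z+i) +
  j(z-i)$ is real for real $z$.  This is why we need Proposition 1 for
  arbitrary analytic $g_k$.
\end{rmk}

\section{Solving the system} \label{main}

For the induction, it is convenient to forget the embedding in
$\CC^{2n}$.

\begin{df}
  A \textbf{system of length $n$} is an irreducible affine variety $V$
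  together with regular functions $x_1, \dots, x_n, y_1, \dots, y_n$
  on $V$.  The terms ``broad'', ``weakly free'' and ``solution'' are
  defined for systems as in the introduction.
\end{df}

\begin{thm}
  \label{systems}
  The solutions of a broad and weakly free system are Zariski dense.
\end{thm}

The Main Theorem is a special case.

\begin{proof}
  We use induction on the length $n$.  If $n=0$, every point is a
  solution, so let $n \ge 1$.  The hypotheses pass to every nonempty
  affine open subset of $V$.  It therefore suffices to find one
  solution, and we may replace $V$ by such a subset when doing so.

  Let $v_1, \dots, v_n$ be given by Lemma \ref{transversal}; after
  renumbering, $v_1 = x_1$.  Start with $r := 1$.  As long as some
  $x_l$ with $l>r$ is algebraic over $\CC(v_1, \dots, v_r)$,
  interchange the indices $l$ and $r+1$ and increase $r$ by one.  When
  this process stops, $x_l$ is algebraic over $\CC(v_1, \dots,
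  v_{l-1})$ for $2 \le l \le r$, and $x_l$ is transcendental over
  $\CC(v_1, \dots, v_r)$ for $l > r$.  Since the $v_k$ are
  algebraically independent, we have $v_l = y_l$ for $2 \le l \le r$.
  Thus the components of the map
  \begin{equation*}
    \pi := (x_1, \dots, x_r, y_2, \dots, y_r):V \into \CC^{2r-1}
  \end{equation*}
  are nested generators of a field $L$.  Let $W$ be the Zariski
  closure of $\pi(V)$.  It is irreducible of dimension $r$, with
  function field $L$.

  Passing to an affine open subset, we may assume that $V$ is smooth
  and that, at every point of $V$, the differentials $dv_1, \dots,
  dv_n$ are independent, as are $dv_1, \dots, dv_r, dx_l$ for each
  $l>r$. \medskip

  \noindent\textbf{Claim:} There is a countable union $E$ of proper
  closed subvarieties of $W$ such that, for every $w \in W \setminus
  E$, there is a $p \in \pi^{-1}(w)$ satisfying
  \begin{equation}
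    \label{rest}
    x_l(p) \notin \RR \quad\text{and}\quad y_l(p) = j(x_l(p))
    \qquad\text{for } l = r+1, \dots, n.
  \end{equation}

  To prove the claim, note that $dx_k \wedge dv_1 \wedge \cdots \wedge
  dv_r$ vanishes identically for $k \le r$.  Hence $\pi$ has constant
  rank $r$, and its nonempty fibers are manifolds of dimension $\dim V
  - r$, with tangent spaces $\ker dv_1 \cap \cdots \cap \ker dv_r$.
  On every irreducible component $F$ of a fiber, the functions
  $v_{r+1}, \dots, v_n$ therefore have independent differentials, and
  $x_{r+1}, \dots, x_n$ are nonconstant.  In particular, $F$ with the
  functions $x_l, y_l$, for $l>r$, is a broad system of length $n-r$.

  For distinct $k,l > r$ and $\left(\begin{smallmatrix} a&b\\
      c&d \end{smallmatrix}\right) \in \GL_2(\QQ)$, the equation
  $x_l(cx_k+d) = ax_k+b$ defines a closed subset of $V$ of dimension
  less than $\dim V$.  By the theorem on the dimension of fibers, the
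  points of $W$ over which this subset has a fiber of dimension $\dim
  V - r$ lie in a proper closed subvariety of $W$.  By Chevalley's
  theorem, so do the points of $W \setminus \pi(V)$.  Let $E$ be the
  union of these countably many subvarieties.  For $w \notin E$, the
  fiber $\pi^{-1}(w)$ is nonempty, and each of its components is a
  broad and weakly free system of length $n-r$.  The inductive
  hypothesis gives a solution of this system, which proves the claim.
  \medskip

  Now let $S$, $P$ and $\iota$ be given by Proposition
  \ref{nested_prop}.  The images under $\iota$ of the components of
  $\pi$ define a holomorphic map $\theta:P \into W$.  Since $\iota$ is
  injective, the preimage under $\theta$ of a proper closed subvariety
  of $W$ lies in the zero set of a nonzero holomorphic function.  By
  Lemma \ref{sections}(1), we have $\theta(q) \notin E$ for almost
  every $q \in P_\RR$.  Put
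  \begin{equation*}
    Z := \big\{(q,p) \in P \times V:\ \pi(p) = \theta(q) \text{ and }
    p \text{ satisfies } \eqref{rest}\big\},
  \end{equation*}
  an analytic subset of an open subset of $P \times V$.  By the claim,
  the projection of $Z$ to $P$ contains almost every point of $P_\RR$.
  So by Lemma \ref{sections}(3), after shrinking $P$, there is a
  holomorphic map $\sigma:P \into V$ such that $\pi \circ \sigma =
  \theta$ and every value of $\sigma$ satisfies \eqref{rest}.

  For $k \in \{1\} \cup S$, put $g_k := \iota(x_k)$.  These are
  functions of $z$ alone, real for real $z$, nonconstant and pairwise
  inequivalent, and $g_1(z) = z$.  We apply Proposition 1 with $h :=
  y_1 \circ \sigma$.  This gives a point $q = (z,(t_k)_{k \in S}) \in
  P$ such that no $g_k(z)$ is real, $h(q) = j(z)$, and $t_k =
  j(g_k(z))$ for $k \in S$.

  The point $p := \sigma(q)$ is a solution.  Indeed, the equations of
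  index $k \in \{1\} \cup S$ hold by the choice of $q$, the other
  equations of index $k \le r$ hold by Proposition
  \ref{nested_prop}(3), and those of index $k>r$ hold by \eqref{rest}.
\end{proof}

\section{Conclusion} \label{conclusion}

It remains to prove the other two results stated in the introduction.

\begin{proof}[Proof of Corollary 1]
  (1) Replacing $F$ by one of its factors, we may assume that $F$ is
  irreducible and involves some $y_k$.  Let $V$ be the set of all
  $(z,y) \in \CC^{1+n}$ such that $F(z,y) = 0$ and $z$ is not a pole
  of any $g_l$, and put $x_l := g_l(z)$.  The functions $z$ and $y_l$,
  for $l \ne k$, are algebraically independent on $V$, and hence so
  are $x_k$ and the $y_l$ with $l \ne k$.  Thus $V$ is a broad and
  weakly free system.  By Theorem \ref{systems}, the nonconstant
  function $z$ takes infinitely many values on its solutions.

  (2) Apply the Main Theorem to $X \times W$ and project to $W$.
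\end{proof}

\begin{proof}[Proof of Theorem 1]
  Let $K := \CC(V)$.  By (ii), Rado's Theorem applies to the subsets
  $\{(dx_k,0), (0,dy_k)\}$ of $\Omega_{K/\CC} \oplus
  \Omega_{K/\CC(x)}$.  So there is a set $S \subseteq \{1, \dots,
  n\}$, with complement $S'$, such that $(x_k)_{k \in S}$ is
  algebraically independent over $\CC$ and $(y_k)_{k \in S'}$ is
  algebraically independent over $\CC(x)$.

  Let $V_0$ be a nonempty Zariski open subset of $V$; we look for a
  solution in $V_0$ all of whose coordinates $x_k$ lie in $\HH$.
  Making $V_0$ smaller, we may assume that it is smooth, that $x$ maps
  it submersively into the smooth locus of $X$, and that for every
  $(\tau,\eta) \in V_0$,
  \begin{itemize}
  \item[($\dagger$)] $T_\tau X$ projects onto $\CC^S$, the tangent
    space $T \subseteq \CC^n$ at $\eta$ to the fiber of $V_0$ over
    $\tau$ projects onto $\CC^{S'}$, and no $\eta_k$ equals $0$ or
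    $1728$.
  \end{itemize}
  Near the point given by (i), the variety $X$ has a holomorphic
  parametrization that sends real points to real points, and a nonzero
  holomorphic function vanishes only on a set of real parameters of
  measure zero.  Moreover, $x(V_0)$ contains a nonempty Zariski open
  subset of $X$, and $V$ is free.  Hence there is a point $(\tau,\eta)
  \in V_0$ such that $\tau$ is real, its coordinates are irrational
  and pairwise inequivalent, and $T_\tau X$ contains a vector $(c_1,
  \dots, c_n)$ with all $c_k > 0$.

  We choose a local parametrization $g(z,v)$ of $X$ that sends real
  points to real points and satisfies $g(0) = \tau$ and $\partial_z
  g(0) = (c_1, \dots, c_n)$.  We extend it to a local parametrization
  $\big(g(z,v), Y(z,v,q)\big)$ of $V_0$ with $Y(0) = \eta$.  Let $a_k
  \in G$ satisfy $j(a_k(i)) = \eta_k$.  In the notation of Proposition
  \ref{limit_prop}, the maps
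  \begin{equation*}
    \Psi_\nu(w,\omega,q) := j\big(g(\phi_{s_\nu}(w,\omega))\big) -
    Y\big(\phi_{s_\nu}(w,\omega), q\big)
  \end{equation*}
  converge uniformly near $(i,0,0)$ to
  \begin{equation*}
    \Psi(w,\omega,q) := \big(j(a_k(w + \ell_k(\omega)))\big)_{k \le n}
    - Y(0,0,q).
  \end{equation*}
  We have $\Psi(i,0,0) = 0$.  The image of the derivative of $\Psi$ at
  this point is $\diag(\lambda)\, T_\tau X + T$, where $\lambda_k :=
  (j \circ a_k)'(i)/c_k$, and $\lambda_k \ne 0$ by ($\dagger$).

  By ($\dagger$) again, there are an $(n \times |S|)$-matrix $A$ with
  columns in $T_\tau X$ and an $(n \times |S'|)$-matrix $B$ with
  columns in $T$ such that the rows of $A$ indexed by $S$, and those
  of $B$ indexed by $S'$, are independent.  By Laplace expansion,
  $\det\big(\diag(\lambda) A \mid B\big)$ is a polynomial in $\lambda$
  in which $\prod_{k \in S} \lambda_k$ has a nonzero coefficient.
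  Composing $a_k$ with a rotation about $i$ multiplies $\lambda_k$ by
  an arbitrary number of modulus $1$, and a nonzero polynomial does
  not vanish identically on a product of circles.  We may therefore
  choose the $a_k$ so that $\Psi$ is a submersion at $(i,0,0)$.

  For large $\nu$, the map $\Psi_\nu$ then has a zero near $(i,0,0)$.
  This zero gives a solution in $V_0$, and its coordinates $x_k$ lie
  in $\HH$ by Proposition \ref{limit_prop}.
\end{proof}

\end{document}
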